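\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Int}{\operatorname{int}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Aspherical 4-manifolds with infinitely many smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed aspherical 4-manifold with infinitely many smooth structures. Their universal covers are pairwise nondiffeomorphic: one is the standard $\R^4$, and the others are small exotic $\R^4$'s. The manifold has word hyperbolic fundamental group, and it may be chosen orientable or nonorientable.
\end{abstract}

\maketitle

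\section{Introduction}

According to the Borel conjecture, the fundamental group of a closed aspherical manifold should determine it up to homeomorphism. The corresponding statement for diffeomorphisms is false in dimensions $n\geq5$, already for tori \cite{Wall}, but its failure there is limited in two ways. In these dimensions a closed manifold has only finitely many smooth structures, and a contractible open manifold has only one \cite{KS}. In particular, any difference between two smoothings of an aspherical manifold disappears in the universal cover.

In dimension four, the first exotic pairs of closed aspherical manifolds were found by Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}. Baykur \cite{Baykur} then produced, for each $n$, an example (depending on $n$) with at least $n$ smooth structures. Both papers compare minimal genera of surfaces in an intermediate cover. Baykur explains why that comparison cannot yield an infinite family, and asks whether any closed nonorientable 4-manifold has infinitely many smooth structures \cite[Question~7]{Baykur}. The authors of \cite{DHHRS} ask in their Remark~4.3 whether their examples have diffeomorphic universal covers. We show that neither of the high-dimensional limitations holds in dimension four.

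\begin{theorem}\label{thm:main}
There is a closed aspherical 4-manifold with infinitely many smooth structures whose universal covers are pairwise nondiffeomorphic.
\end{theorem}

Since there are only countably many closed smooth manifolds, this is the largest possible number of smooth structures. To state the result in full, recall that an exotic $\R^4$ is \emph{small} if each of its compact codimension-zero submanifolds embeds smoothly in $\R^4$.

\begin{theorem}\label{thm:precise}
There are closed, smooth, aspherical 4-manifolds $Q_0,Q_1,Q_2,\dots$, which may be taken all orientable or all nonorientable, with the following properties.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item They are homeomorphic, and their fundamental group is word hyperbolic.
\item The universal cover of $Q_0$ is diffeomorphic to $\R^4$. For $k\geq1$, the universal cover of $Q_k$ is a small exotic $\R^4$.
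\item Suppose that some prime divides exactly one of $j$ and $k$. Then, for any smooth homotopy 4-spheres $S$ and $S'$, the universal covers of $Q_j\#S$ and $Q_k\#S'$ are not diffeomorphic.
\end{enumerate}
\end{theorem}

This answers Baykur's question. It also shows that an exotic $\R^4$ can cover a closed smooth manifold (cf.~\cite[Problem~4.79]{Kirby}). On this last point, an OpenAI preprint of December 2026 announces exotic 4-spheres. Granting that result, Verjovsky \cite{Verjovsky} deduces that summing with such a sphere changes the smooth structure of $T^4$ or of a closed hyperbolic 4-manifold, and makes the universal cover a \emph{large} exotic $\R^4$. We do not use these results, and by (c) the differences among our examples cannot be produced or removed by sums with homotopy spheres.

As in \cite{DHHRS}, the closed manifolds come from Davis' reflection group trick \cite{Davis83}. The new ingredient is the chamber $X_k$, a homotopy circle whose universal cover resembles a periodic, two-sided Casson tower. In this tower, kinky handles alternate with copies of a manifold $G_k$ that we call a \emph{switch}. It is obtained from $G_0$ by a torus surgery with parameter $k$. The attaching circle of $G_0$ bounds an embedded disk, so for $k=0$ the tower is a union of smooth balls. For general $k$, a piece of the tower containing $n$ switches embeds in a closed 4-manifold for which a certain sum of Seiberg--Witten invariants equals $\pm k^n$. Modulo a prime $p$, therefore, the tower behaves like the standard $\R^4$ exactly when $p$ divides $k$. We build the chambers in \S\ref{sec:input} and the closed manifolds in \S\ref{sec:reflection}. The gauge theory is in \S\ref{sec:SW}, and in \S\ref{sec:covers} we recover the prime divisors of $k$ from the universal cover of $Q_k$.

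Several of the ideas are borrowed. The switch is a thickened knot exterior, embedded with the help of two vanishing cycles; this is adapted from Gompf's infinite order corks \cite{GompfCorks}. Varying a surgery on a nullhomologous torus, starting from a symplectic model, is the method of Fintushel, Park and Stern \cite{FPS}. Building small exotic $\R^4$'s from disk complements and towers, and detecting them by cutting and pasting in closed manifolds, goes back to \cite{Casson,DF,BG}; our invariant refines the criterion in \cite[\S2]{GompfActions}. Finally, enlarging the unwanted chambers to balls is a device from \cite{DHHRS}, and the nonorientable quotient is Baykur's.

\section{The input manifolds}\label{sec:input}

Manifolds and embeddings are smooth unless we say otherwise, and corners are rounded when necessary.

A \emph{stage} is a compact, connected, oriented 4-manifold with connected boundary, together with two disjoint oriented framed knots in its boundary, the \emph{base} and the \emph{tip}. Given stages $A$ and $A'$, we form a stage $A\cup A'$ by identifying solid torus neighborhoods of the tip of $A$ and the base of $A'$. The identification respects the framings and orientations of the knots, and is compatible with the orientations of the 4-manifolds.

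Call a stage \emph{cappable} if attaching a 2-handle along its tip yields a 4-ball in whose boundary the base is a $0$-framed unknot. In other words, the capped stage is itself a 2-handle with the base as its framed attaching circle. It follows that $A\cup A'$ is cappable whenever $A$ and $A'$ are. By van Kampen's theorem and excision, the tip of a cappable stage $A$ normally generates $\pi_1(A)$, and $H_*(A,\mathrm{tip})=0$.

\begin{proposition}\label{prop:stages}
There are cappable stages $H$ and $G_k$, $k\geq0$, such that:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item the base of $H$ is nullhomotopic in $H$;
\item $G_k$ is obtained from $G_0$ by cutting out and regluing a copy of $T^2\times D^2$ in its interior;
\item $G_k$ is diffeomorphic to $I\times N$, where $N$ is the exterior of a knot in $S^3$; and
\item the base of $G_0$ bounds a properly embedded disk over which its framing extends.
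\end{enumerate}
\end{proposition}

We construct these stages inside closed manifolds that will be needed again in \S\ref{sec:SW}.

\subsection{The ambient manifold}\label{subsec:block}
Write $T^4=S^1\times T^3$, with coordinates $(a;x,y,z)$ in $\R/\Z$, and fix $0<\delta\ll\varepsilon\ll1$. Consider the disjoint circles in $T^3$
\begin{align*}
\ell_x&=\{y=\tfrac12,\ z=\tfrac14\}, & \ell_y&=\{x=\tfrac12,\ z=-\tfrac14\},\\
\ell_z&=\{x=0,\ y=0\}, & \ell_y'&=\{x=\tfrac14,\ z=-\tfrac14\}.
\end{align*}
Let $F_x,F_y,F_z,F_y'\subset T^4$ be their products with $S^1$. Let $r$ denote the distance from $\ell_x$ in $T^3$, and define a fifth torus
\[
\tau=\{a=0,\ r=3\varepsilon\}.
\]
We write $\nu$ for the closed $\varepsilon$-neighborhood of any of these five tori. These neighborhoods are disjoint copies of $T^2\times D^2$. The boundary of each is a product of three circles in the evident way, and we frame a coordinate circle in it by its parallel copies. We call this the \emph{product framing}.

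Let $F$ be a regular fiber of a rational elliptic surface $E(1)$ with nodal singular fibers. Its exterior is simply connected. A vanishing cycle in the boundary of the exterior bounds a properly embedded disk, a \emph{thimble}, whose framing differs by one twist from the framing given by the fiber \cite[Chapters~3 and~8]{GS}. Form the fiber sum
\[
B=E(1)\,\#_{F=F_x}\,T^4\,\#_{F_y=F}\,E(1),
\]
matching parallel copies of $F$ with parallel copies of $F_x$ and $F_y$. We choose the identifications so that a vanishing cycle goes to an $x$-circle in $\partial\nu F_x$, and to a $y$-circle in $\partial\nu F_y$. After an isotopy, any given one of these circles bounds a thimble, with framing $\pm1$ relative to the product framing. Orient $B$ by $da\wedge dx\wedge dy\wedge dz$.

Let $V\subset T^3$ be the $2\varepsilon$-neighborhood of $\ell_z$. On the boundary of a tube about $\ell_z$, let $\zeta$ be the class of a $z$-circle and $\lambda$ the class of the boundary of a normal disk. Let $V_k$ be the solid torus obtained from $V$ by removing the $\varepsilon$-tube and refilling it so that $\zeta+k\lambda$ bounds a disk. Replacing $S^1\times V$ by $S^1\times V_k$ will be called \emph{$k$-surgery} on $F_z$, and the resulting manifold is denoted $B_k$. By \emph{$\infty$-surgery} we mean the original filling, in which $\lambda$ bounds a disk.

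\subsection{The stages}\label{subsec:stages}

\begin{proof}[Proof of Proposition~\ref{prop:stages}]
\emph{The kinky handle $H\subset B$.} The punctured torus
\[
L=\{a=0,\ x=\tfrac14,\ r\geq4\varepsilon\}
\]
has its boundary on $\partial\nu\tau$. It contains circles $u=\{z=-\frac14\}$ and $v=\{y=0\}$ that meet once. Translating $u$ in the positive $x$-direction until it reaches $\partial\nu F_y$ sweeps out an annulus, which we complete to a disk with a thimble. Translating $v$ in the negative $x$-direction until it reaches $\partial\nu F_z$ sweeps out a second annulus. Let $H$ be a thin regular neighborhood of the union of $L$, the disk and the second annulus in $B\setminus\Int(\nu\tau\cup\nu F_z)$. Its base is $\partial L$ and its tip is the end of the second annulus on $\partial\nu F_z$. Both get the product framing and an arbitrary orientation.

Thus $H$ is $L\times D^2$ with a 2-handle attached along $u\times\{1\}$, with framing $\pm1$ relative to the surface $L\times\{1\}$. The tip is $v\times\{-1\}$, with the surface framing. The two 2-handles on $u$ and $v$ cancel the two 1-handles of $L\times D^2$, so capping $H$ gives a 4-ball. In its boundary, the surgery on $v$ compresses $L\times\{-1\}$ to a disk. This disk is bounded by the framed pushoff of the base, so the base is a $0$-framed unknot. Hence $H$ is cappable. The base represents the commutator of $u$ and $v$, and $u$ is nullhomotopic in $H$. This proves (a).

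\smallskip
\emph{The knot exterior $N\subset B$.} Let $\Sigma=\{z=0\}\setminus\Int V\subset T^3$. This punctured torus contains circles $b_x=\{y=\frac12\}$ and $b_y=\{x=\frac12\}$ that meet once. Translate $\{\frac13\}\times b_x$ in the positive $z$-direction until it reaches $\partial\nu F_x$, and translate $\{\frac23\}\times b_y$ in the negative $z$-direction until it reaches $\partial\nu F_y$. Adding thimbles to the resulting annuli gives two disjoint disks. Each meets the hypersurface $S^1\times\Sigma$ only along its boundary, and both miss $\nu\tau$, $\nu F_y'$ and $S^1\times V$. Let $N$ be the two-sided hypersurface obtained from $S^1\times\Sigma$ by ambient surgery along these disks.

Abstractly, $N$ is the result of $\pm1$-surgeries, relative to the surface framings, on $\{\frac13\}\times b_x$ and $\{\frac23\}\times b_y$. It is therefore the exterior of the binding $J$ of an open book with page $\Sigma$, whose monodromy consists of one Dehn twist (of some sign) about each of $b_x$ and $b_y$. This is an open book of $S^3$, and its page $\{0\}\times\Sigma$ is a plumbing of two Hopf bands with cores $b_x$ and $b_y$. We will use two consequences. For $q\in\partial\Sigma$, the circle $S^1\times\{q\}$ is a meridian of $J$; and $\{0\}\times b_y$ is unknotted in $S^3$.

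\smallskip
\emph{The switch $G_k\subset B_k$.} Put $I=[-\delta,\delta]$. Thicken $N$ to $I\times N$, using $z$ as the $I$-coordinate away from the two surgery disks, and let
\[
G_k'=(I\times N)\cup(S^1\times V_k).
\]
We join $G'_k$ to $\partial\nu\tau$ and to $\partial\nu F_y'$ by the annuli
\begin{align*}
A_-&=\{a=0,\ x=0,\ 2\varepsilon\leq y\leq1-2\varepsilon,\ \delta\leq z\leq1-\delta,\ r\geq4\varepsilon\},\\
A_+&=\{x=y=\tfrac14,\ -\tfrac14+\varepsilon\leq z\leq-\delta\}.
\end{align*}
The first is a rectangle with a round hole, and the second is $S^1$ times a segment. They miss each other, the surgery disks, $\nu F_x$ and $\nu F_y$, and each meets $G_k'$ in one boundary circle. Let $G_k$ be the union of $G_k'$ with thin neighborhoods of $A_\pm$ in $B_k\setminus\Int(\nu\tau\cup\nu F_y')$. Its base is $A_-\cap\partial\nu\tau$ and its tip is $A_+\cap\partial\nu F_y'$, with the product framings and with orientations independent of $k$. Property (b) is immediate.

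The neighborhoods of $A_\pm$ are collars on solid tori in $\partial G_k'$. So we may identify $G_k$ with $G_k'$, where the base is now $A_-\cap G_k'$, framed by $\partial/\partial a$, and the tip is $A_+\cap G_k'$, framed by $\partial/\partial y$. The solid torus $V_k$ meets $I\times\Sigma$ in the annulus $I\times\partial\Sigma$. The core $\lambda$ of this annulus meets the meridian $\zeta+k\lambda$ of $V_k$ once, so $V_k$ is a collar on $I\times\partial\Sigma$. Absorbing this collar gives $G_k\cong I\times N$, which is (c).

For every $k$, this diffeomorphism takes the tip to $\{-\delta\}\times S^1\times\{(\frac14,\frac14)\}$. Slide the point $(\frac14,\frac14)$ down the diagonal to a point $q\in\partial\Sigma$. The path misses $b_x$ and $b_y$, so the tip is isotopic to the meridian $\{0\}\times S^1\times\{q\}$, framed by $\{0\}\times\partial N$. Capping $G_k$ therefore gives $I\times\widehat N$, where $\widehat N$ is $N$ with a 3-dimensional 2-handle attached along a meridian. Since $\widehat N$ is the complement in $S^3$ of a neighborhood of a subarc of $J$, it is a 3-ball. Thus the capped stage is a 4-ball.

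It remains to identify the base in the boundary of this ball. By (b), that is a question independent of $k$, so let $k=0$. Consider the arc $\alpha=\{a=0,\ x=0\}$ in the page $\{0\}\times\Sigma$. The two $z$-circles $\{x=0,\ y=\pm2\varepsilon\}$ bound disjoint meridian disks of $V_0$. Together with the strip $I\times\alpha$, these form a disk in the level $a=0$ whose boundary is the base. The field $\partial/\partial a$ is normal to this disk. This proves (d), and shows that the base is $0$-framed in the boundary of the 4-ball.

Choose the collar structure on $V_0$ so that the two meridian disks are the collars on $I\times\partial\alpha$. The base then becomes $\partial(I\times\alpha)$, which the isotopy of the tip above avoids. So the base is the double of the arc $\alpha\subset\widehat N$. Closing up $\alpha$ along a subarc of $J$ gives a curve in the page isotopic to $b_y$, which is unknotted. Hence $\alpha$ is a trivial arc in $\widehat N$, and its double is an unknot. Thus $G_k$ is cappable.
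\end{proof}

\subsection{The chambers}
A \emph{chain} is a stage of the form
\[
C_k^n=G_k\cup H\cup\dots\cup G_k\cup H,
\]
with $n\geq1$ copies of each piece. Chains are cappable. Let $X_k$ be obtained from $C_k^1$ by gluing its tip to its own base. Unwrapping this gluing gives an infinite cyclic cover
\[
\widetilde X_k=\cdots\cup G_k\cup H\cup G_k\cup H\cup\cdots,
\]
which is exhausted by chains. The manifold $X_k$ is compact and oriented, with connected boundary. It differs from $X_0$ by a torus surgery in the interior, so $\partial X_k=\partial X_0$.

\begin{proposition}\label{prop:chambers}
Each $X_k$ is homotopy equivalent to $S^1$, with universal cover $\widetilde X_k$. The identity $\partial X_k\to\partial X_0$ extends to a homeomorphism $X_k\to X_0$.
\end{proposition}

\begin{proof}
The tip of $G_k$ normally generates $\pi_1(G_k)$ and is nullhomotopic in the next copy of $H$. So $\pi_1(G_k)$ maps trivially to $\pi_1(\widetilde X_k)$. The same follows for $\pi_1(H)$, which is normally generated by a loop in the next copy of $G_k$. By van Kampen's theorem, $\widetilde X_k$ is simply connected. Chains have no homology above degree one, so $\widetilde X_k$ is contractible.

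The homomorphism $\pi_1(\partial X_k)\to\pi_1(X_k)=\Z$ counts intersections with the gluing solid torus and does not depend on $k$. As $X_0$ is aspherical, the identity of the boundary extends to a homotopy equivalence $X_k\to X_0$. Now apply the theorem of Freedman and Quinn \cite[\S11.5]{FQ}: a homotopy equivalence of compact aspherical 4-manifolds with polycyclic fundamental group that restricts to a homeomorphism of boundaries is homotopic, rel boundary, to a homeomorphism.
\end{proof}

Deleting a thin collar from $G_k\subset X_k$ leaves a copy of $G_k$ in $\Int X_k$ that still contains the surgery region. We call this copy the \emph{switch of $X_k$}. More generally, given an embedded copy of $G_m$ in the interior of a 4-manifold, \emph{resetting} it means replacing it by $G_0$ as in Proposition~\ref{prop:stages}(b).

\section{The reflection group trick}\label{sec:reflection}

\subsection{The closed manifolds}\label{subsec:closed}
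We recall the construction from \cite{Davis83,DavisBook}, in the notation of \cite[\S3]{DHHRS}. Fix a smooth triangulation $\mathcal T$ of $\partial X_0=\partial X_k$ that is flag and in which every 4-cycle has a diagonal. One exists by \cite[Proposition~2.13]{PS}. Let $W$ be the right-angled Coxeter group generated by the vertices of $\mathcal T$, with adjacent vertices commuting. The manifold $D(X_k)$ is a union of \emph{chambers} $wX_k$, $w\in W$, in which $wX_k$ and $wsX_k$ are glued along the 3-cell dual to the vertex $s$. The group $W$ acts on $D(X_k)$ smoothly, properly and cocompactly, and the generators reverse orientation. For a torsion-free subgroup $W_0\leq W$ of finite index, put
\[
Q_k=D(X_k)/W_0.
\]

We allow two choices of $W_0$. An element of $W$ of finite order is conjugate to a product of distinct vertices of one simplex. If it is nontrivial, its image in the abelianization $\bigoplus_s\Z/2$ thus has between one and four nonzero coordinates. So the commutator subgroup is torsion-free, and it gives an orientable quotient. The preimage of the subgroup generated by a vector with exactly five nonzero coordinates is also torsion-free, and it gives a nonorientable quotient \cite[\S2]{Baykur}. Fix either choice for all $k$.

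Applied in every chamber, the homeomorphism of Proposition~\ref{prop:chambers} gives an equivariant homeomorphism $D(X_k)\to D(X_0)$. Hence $Q_k$ is homeomorphic to $Q_0$.

\subsection{The universal covers}
Let $R_k$ be the universal cover of $Q_k$. The switches of the chambers lift to a locally finite family of disjoint copies of $G_k$, the \emph{switches of $R_k$}. Resetting all of them turns $R_k$ into $R_0$. Indeed, both covers are assembled in the same pattern, from copies of $\widetilde X_k$ and $\widetilde X_0$ respectively. Fix one lift $G^*\subset R_k$ of the switch in the chamber of the identity.

\begin{lemma}\label{lem:cover}
Let $K\subset R_k$ be a compact codimension-zero submanifold containing $G^*$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item There is an embedding of $K$ in a chain $C_k^n$ that carries $G^*$ identically to one of the switches of the chain. In particular, $K$ embeds in $\R^4$.
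\item If $k=0$, then $K$ lies in the interior of a smooth 4-ball in $R_0$. Consequently $R_0$ is diffeomorphic to $\R^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the chambers by word length, and let $P_m$ be the union of the first $m$. The interiors of the $P_m$ exhaust $D(X_k)$. Each chamber meets the union of its predecessors in a PL 3-disk, and $P_m$ is PL homeomorphic to a boundary sum of $m$ copies of $\pm X_k$ \cite[Lemmas~3.1 and~3.2]{DHHRS}. The homeomorphism is constructed from isotopies in boundary collars, so we may take it to be the identity near the switch of the first chamber. In dimension four, a PL homeomorphism can be smoothed relative to a closed set near which it is already a diffeomorphism \cite{Cerf,HM}. Thus $\Int P_m$ is diffeomorphic to the interior of the boundary sum, by a map that is the identity on this switch.

By van Kampen's theorem, $P_m\to D(X_k)$ is injective on fundamental groups. So the component of the preimage of $\Int P_m$ in $R_k$ that contains $G^*$ is a universal cover of $\Int P_m$. For large $m$ this component contains $K$. The universal cover of the boundary sum consists of copies of $\pm\widetilde X_k$, glued along disjoint boundary 3-disks in the pattern of a tree. By compactness, $K$ lies in the interior of a finite boundary sum
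\[
C_1\,\natural\,C_2\,\natural\cdots\natural\,C_l
\]
indexed by a subtree, where the $C_i$ are chains in distinct copies of $\pm\widetilde X_k$ and $G^*$ is a switch of $C_1$. We take the chains long enough that the summing disks avoid their bases and tips.

For (a), attach 2-handles along the tips of $C_2,\dots,C_l$. These summands become 4-balls. The enlarged boundary sum is then diffeomorphic to $C_1$, by a map that is the identity on $G^*$. Capping $C_1$ as well embeds $K$ in a 4-ball.

For (b), Proposition~\ref{prop:stages}(d) provides a 2-handle on the tip of $C_i$ inside the next copy of $G_0$. So each $C_i$ can be enlarged to a 4-ball within its own copy of $\pm\widetilde X_0$. The boundary sum of these balls is a ball, whose interior is an open subset of $R_0$ containing $K$. Shrinking it slightly gives the required ball. Hence $R_0$ is a union of smooth balls, each in the interior of the next. By the disk theorem, the region between consecutive balls is $S^3\times[0,1]$, so $R_0\cong\R^4$.
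\end{proof}

It follows that every $R_k$ is homeomorphic to $\R^4$, and that every $Q_k$ is aspherical.

\subsection{The fundamental group}
The next lemma plays no part in distinguishing the smooth structures.

\begin{lemma}\label{lem:hyperbolic}
The group $\pi_1(Q_k)$ is word hyperbolic.
\end{lemma}

\begin{proof}
Let $\widetilde{\mathcal T}$ be the lifted triangulation of $\partial\widetilde X_k$, and let $\widetilde W$ be its right-angled Coxeter group. Then $\pi_1(Q_k)$ has finite index in $\Gamma=\widetilde W\rtimes\Z$, where $\Z$ permutes the generators by deck transformations \cite[\S11.1]{DavisBook}. The group $\Gamma$ acts on the Cayley graph $\Lambda$ of $\widetilde W$. There are finitely many orbits of edges, the edge stabilizers have order two, and the vertex stabilizers are the conjugates of $\Z$.

The graph $\Lambda$ is the 1-skeleton of a simply connected cube complex with vertex links $\widetilde{\mathcal T}$. By our choice of $\mathcal T$, the corresponding complex for $W$ is CAT$(-1)$ when its cubes are small regular hyperbolic cubes; see \cite[4.2.C]{Gromov} and \cite[\S12.6]{DavisBook}. Use the same cubes for $\widetilde W$. The new links cover the old ones, so they are locally CAT$(1)$ with no closed geodesics shorter than $2\pi$. There are finitely many shapes of cells, so the complex is CAT$(-1)$ and quasi-isometric to $\Lambda$ \cite[Chapters~I.7 and~II.5]{BH}. Thus $\Lambda$ is hyperbolic.

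Next consider an embedded cycle of length $n$ in $\Lambda$ through a given edge, labeled $s$. Its labels span a connected subgraph of $\widetilde{\mathcal T}$. Otherwise they would split into two sets generating a free product, and an embedded cycle in the Cayley graph of a free product uses generators from only one factor. So all the labels lie within distance $n$ of $s$. Since $\widetilde{\mathcal T}$ is locally finite, there are only finitely many such cycles; that is, $\Lambda$ is \emph{fine}. By Bowditch's definition \cite{Bowditch}, $\Gamma$ is hyperbolic relative to $\Z$. A finitely generated group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary~2.41]{Osin}.
\end{proof}

\section{Seiberg--Witten invariants}\label{sec:SW}

Let $Z$ be a closed, connected, oriented 4-manifold with $b^+(Z)>1$. For $c\in H^2(Z;\Z)$, let $\SW_Z(c)\in\Z$ be the sum of the Seiberg--Witten invariants of the spin$^c$ structures with first Chern class $c$. This function has finite support and is defined up to an overall sign. We use four known facts.

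\begin{enumerate}[label={\normalfont(SW\arabic*)},leftmargin=*]
\item\label{sw:taubes} If $\omega$ is a symplectic form on $Z$ with canonical class $\kappa$, then $\SW_Z(\kappa)=\pm1$, and $\SW_Z(c)=0$ for all $c\neq\kappa$ with $c\cdot[\omega]=\kappa\cdot[\omega]$ \cite{Taubes1,Taubes2}.
\item\label{sw:sphere} If $Z$ contains an embedded 2-sphere of square zero whose homology class has infinite order, then $\SW_Z=0$ \cite[Lemma~5.1]{FS}.
\item\label{sw:sum} If $S$ is an integral homology 4-sphere, then $\SW_{Z\#S}=\pm\SW_Z$ \cite{KMT}, \cite[Chapter~14]{Froyshov}.
\item\label{sw:mms} Let $Y$ be compact, connected and oriented, with $\partial Y=T^3$ and $b^+(Y)>1$. For a primitive class $\gamma\in H_1(\partial Y)$, let $Y(\gamma)$ be the filling by $T^2\times D^2$ in which $\gamma$ bounds the disk. For $c\in H^2(Y;\Z)$ vanishing on $\partial Y$, let $\sigma_c(\gamma)$ be the sum of $\SW_{Y(\gamma)}$ over all classes that restrict to $c$. If $\zeta,\lambda$ are part of a basis of $H_1(\partial Y)$, then
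\[
\sigma_c(\zeta+k\lambda)=\pm\sigma_c(\zeta)\pm k\,\sigma_c(\lambda),
\]
with signs independent of $c$ \cite{MMS}.
\end{enumerate}

Let $p$ be a prime. We call a closed, connected, oriented 4-manifold \emph{$p$-essential} if it has $b^+>1$ and some value of $\SW$ is not divisible by $p$.

\subsection{Resetting a switch}

\begin{lemma}\label{lem:reset}
Let $Z$ be a compact, connected, oriented 4-manifold, and let $Z'$ be obtained by resetting a copy of $G_k$ in its interior, embedded with either orientation.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item If one of $Z,Z'$ is an integral homology ball with boundary $S^3$, so is the other.
\item If $Z$ is closed and $p\mid k$, then $Z$ is $p$-essential if and only if $Z'$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:stages}(c), the map $H_1(\partial G_k)\to H_1(G_k)$ is an isomorphism, $H_2(G_k)=0$ and $\chi(G_k)=0$. By Mayer--Vietoris, both $H_1(Z)$ and $H_1(Z')$ are isomorphic to $H_1(Z\setminus\Int G_k)$, and $\chi(Z)=\chi(Z')$. When the boundary is $S^3$, being a homology ball is equivalent to $H_1=0$ and $\chi=1$. This proves (a).

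For (b), let $Y$ be the complement of the surgery region, so that $Z=Y(\zeta+k\lambda)$ and $Z'=Y(\zeta)$. In both fillings the core torus is nullhomologous, because $H_2(G_k)=H_2(G_0)=0$. Hence $H_2(Y)$ surjects onto $H_2(Z)$ and $H_2(Z')$, and the three manifolds have the same $b^+$. We may assume that it exceeds $1$.

The kernel of $H^2(Z)\to H^2(Y)$ is generated by the Poincar\'e dual of the core torus, so this map is injective. Each class in $H^2(Z)$ vanishes on the core torus, and hence on $\partial Y$. The same holds for $Z'$. Thus each of the sums $\sigma_c(\zeta+k\lambda)$ and $\sigma_c(\zeta)$ has at most one term, and every value of $\SW_Z$ or $\SW_{Z'}$ occurs as such a sum. By \ref{sw:mms}, the two sums agree modulo $p$ up to sign.
\end{proof}

\subsection{Embedding a chain}
We will use Gompf's symplectic sum theorem \cite{GompfSum} in the following form. Suppose that two closed symplectic 4-manifolds contain symplectic tori of square zero and equal area. Choose any orientation-preserving identification of the tori, covered by any orientation-reversing identification of their normal bundles. Then the resulting fiber sum has a symplectic form that agrees with the given ones away from the tori.

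\begin{lemma}\label{lem:forms}
There are symplectic forms $\omega_0$ and $\omega_1$ on the oriented manifold $B$ with the following properties. For $\omega_0$, the tori $\tau$ and $F_y'$ are symplectic and $F_z$ is Lagrangian. For $\omega_1$, the tori $\tau$ and $F_z$ are symplectic.
\end{lemma}

\begin{proof}
For $s\in\{0,1\}$, consider the symplectic form
\[
\omega_s'=da\wedge(dx+dy+s\,dz)+dy\wedge dz
\]
on $T^4$. The tori $F_x$, $F_y$ and $F_y'$ are symplectic, and $\tau$ is Lagrangian. The torus $F_z$ is Lagrangian for $s=0$ and symplectic for $s=1$. Summing with suitably scaled K\"ahler forms on $E(1)$ gives a symplectic form on $B$, still called $\omega_s'$. It remains to make $\tau$ symplectic, which we do as in \cite[Lemma~1.6]{GompfSum}.

The annulus $\{x=y=\frac12,\ |z|\leq\frac14-\varepsilon\}$ joins $\partial\nu F_y$ to $\partial\nu F_x$. It meets $\tau$ transversely in one point and misses $F_z\cup F_y'$. Cap off its ends in the two simply connected fiber exteriors. The resulting cycle is Poincar\'e dual to a closed 2-form $\eta$ that vanishes near $F_z\cup F_y'$ and has $\int_\tau\eta\neq0$. After adding an exact form supported in $\nu\tau$, we may assume that $\eta|_\tau$ is an area form. Put $\omega_s=\omega_s'+t\eta$ for small $t>0$.
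\end{proof}

\begin{proposition}\label{prop:embed}
Suppose that $p\nmid k$. Then each chain $C_k^n$ embeds in a $p$-essential manifold $Z$, in such a way that resetting any one switch of the chain yields a manifold with $\SW=0$.
\end{proposition}

\begin{proof}
Take $2n$ copies of $B$. Give the odd-numbered copies the form $\omega_0$, and call $F_y'$ their \emph{exit torus}. Give the even-numbered copies the form $\omega_1$, and call $F_z$ their exit torus. For $1\leq i<2n$, sum the exit torus of the $i$th copy with the torus $\tau$ of the next, rescaling the forms successively so that the areas match.

To specify the gluings, recall from \S\ref{subsec:stages} that the tip of $G_k$ or $H$ has the form (coordinate circle in the exit torus)$\times$(point of $\partial D^2$). The base of either has the same form with respect to $\tau$. Since $\mathrm{SL}_2(\Z)$ acts transitively on primitive vectors, there is an orientation-preserving affine identification of the two tori that matches these oriented circles. We use its product with a reflection of $D^2$ matching the two points of $\partial D^2$. This gluing takes tip to base and preserves the product framings.

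We obtain a closed symplectic manifold $(Z_\infty,\omega)$ with disjoint Lagrangian tori $T_1,\dots,T_n$, namely the tori $F_z$ in the odd-numbered copies. For $\mathbf k=(k_1,\dots,k_n)$ with $k_i\in\{0,1,2,\dots,\infty\}$, let $Z(\mathbf k)$ be the result of $k_i$-surgery on each $T_i$. The stages of \S\ref{subsec:stages} meet the gluing 3-tori only in neighborhoods of their bases and tips. So they fit together to give an embedding
\[
C_k^n\subset Z:=Z(k,\dots,k),
\]
and resetting the $i$th switch changes $k_i$ to $0$.

Let $Z^\circ=Z_\infty\setminus\bigcup_i\Int\nu T_i$, which is contained in every $Z(\mathbf k)$. We check that $b^+(Z^\circ)>1$. In each copy of $B$, cap off the punctured torus $\{a=\frac12,\ x=\frac18,\ r\geq\varepsilon\}$ in the fiber exterior. The resulting cycle has intersection number $\pm1$ with a parallel copy of $F_x$ at $r=\frac32\varepsilon$, which has square zero. So the two span a class of positive square. Both avoid $\nu\tau$, $\nu F_y'$ and $\nu F_z$, and hence $b^+(Z^\circ)\geq2n$.

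We claim that $\SW_{Z(\mathbf k)}=0$ if some $k_i=0$. The base of the $i$th copy $G_0$ lies on the parallel copy $\{a=0,\ r=4\varepsilon\}$ of $\tau$, and its framing is the one induced by this torus. Compressing the torus along the disk of Proposition~\ref{prop:stages}(d) gives an embedded sphere of square zero in the same homology class. Since the $T_j$ are Lagrangian, $[\omega]$ lifts to $H^2(Z^\circ,\partial Z^\circ;\R)$, and so its restriction to $Z^\circ$ extends over $Z(\mathbf k)$. The extension is nonzero on the sphere, because $\tau$ is symplectic. The claim follows from \ref{sw:sphere}.

Finally, let $\kappa$ be the canonical class of $Z_\infty$. It vanishes on each Lagrangian torus $T_i$, and hence on $\partial Z^\circ$. Put
\[
\sigma(\mathbf k)=\sum_{c|_{Z^\circ}=\kappa|_{Z^\circ}}\SW_{Z(\mathbf k)}(c).
\]
Apply \ref{sw:mms} to the complement of the $i$th surgery region, and sum over all classes on that complement which restrict to $\kappa|_{Z^\circ}$. By the claim, the terms $\sigma_c(\zeta)$ vanish. So for finite $k_i$,
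\[
\sigma(k_1,\dots,k_i,\dots,k_n)=\pm k_i\,\sigma(k_1,\dots,\infty,\dots,k_n).
\]
It follows that $\sigma(k,\dots,k)=\pm k^n\sigma(\infty,\dots,\infty)$. A class on $Z_\infty$ that agrees with $\kappa$ on $Z^\circ$ differs from $\kappa$ by a combination of the duals of the $T_i$, so it has the same product with $[\omega]$ as $\kappa$. By \ref{sw:taubes}, $\sigma(\infty,\dots,\infty)=\pm1$. Thus a sum of values of $\SW_Z$ equals $\pm k^n$, and $Z$ is $p$-essential.
\end{proof}

\section{Exotic universal covers}\label{sec:covers}

\subsection{A set of primes}
For a connected open 4-manifold $R$, let $\mathcal P(R)$ be the set of primes $p$ for which there is an embedded copy $A\subset R$ of some $G_m$ with the following property:
\begin{quote}
every compact, connected, codimension-zero submanifold $K\subset R$ with $A\subset\Int K$ embeds in a $p$-essential manifold that ceases to be $p$-essential when $A$ is reset.
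\end{quote}
No orientation of $R$ enters the definition, so $\mathcal P(R)$ is invariant under all diffeomorphisms.

\begin{proposition}\label{prop:primes}
Let $S$ be a homotopy 4-sphere and let $R$ be the universal cover of $Q_k\#S$. Then $\mathcal P(R)$ is the set of primes that do not divide $k$.
\end{proposition}

\begin{proof}
Form the connected sum away from the switches. Then $R$ is obtained from $R_k$ by summing with copies of $\pm S$ along a locally finite family of disjoint balls that miss the switches.

Suppose first that $p\nmid k$, and take $A=G^*$. Any $K$ as in the definition lies in the connected sum of a compact submanifold $K_0\subset R_k$ containing $G^*$ with finitely many copies of $\pm S$. By Lemma~\ref{lem:cover}(a) and Proposition~\ref{prop:embed}, $K_0$ embeds in a $p$-essential manifold $Z$ whose invariants vanish when $G^*$ is reset. So $K$ embeds in the sum of $Z$ with finitely many homotopy spheres. By \ref{sw:sum}, this sum has the same two properties. Hence $p\in\mathcal P(R)$.

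Now suppose that $p\mid k$, and let $A\subset R$ be any embedded copy of any $G_m$. It need not be related to the switches of $R$. We must find a submanifold $K$ for which the defining property fails.

Let $R^0$ be the result of resetting all the switches of $R$. By Lemma~\ref{lem:cover}(b), it is $\R^4$ summed with a locally finite family of homotopy spheres. So every compact subset of $R^0$ lies in the interior of a homology ball with boundary $S^3$. To find one, take a large ball in $\R^4$ whose boundary misses the centers of the summing balls, and push that boundary radially off the summing balls.

Let $\mathcal I$ be the finite set of switches of $R$ that meet $A$. Let $R^{\mathcal I}$ be obtained from $R$ by resetting all the other switches, so that $A\subset R^{\mathcal I}$. Choose a homology ball in $R^0$ as above, whose interior contains the reset members of $\mathcal I$ and the part of $A$ outside them. Restoring the members of $\mathcal I$ turns it into a submanifold $\Omega\subset R^{\mathcal I}$ with $A\subset\Int\Omega$. Let $\Omega'$ be the result of resetting $A$ in $\Omega$. By Lemma~\ref{lem:reset}(a), both $\Omega$ and $\Omega'$ are homology balls with boundary $S^3$.

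Let $\mathcal J$ be the finite set of switches outside $\mathcal I$ whose reset copies in $R^{\mathcal I}$ meet $\Omega$. Take the union of $\Omega$ with these copies, and restore the members of $\mathcal J$. This gives a compact subset of $R$. Choose $K$ to contain it in its interior.

Consider any embedding of $K$ in a $p$-essential manifold $Z$, and let $Z'$ be the result of resetting $A$. The members of $\mathcal J$ are disjoint from $A$, so we may reset them in both $Z$ and $Z'$. Call the results $Z_{\mathcal J}$ and $Z'_{\mathcal J}$. By Lemma~\ref{lem:reset}(b), $Z_{\mathcal J}$ is $p$-essential. By the choice of $K$, it contains $\Omega$, and $Z'_{\mathcal J}$ is obtained from it by replacing $\Omega$ with $\Omega'$. Thus $Z_{\mathcal J}$ and $Z'_{\mathcal J}$ are connected sums of one and the same closed manifold with homology 4-spheres. By \ref{sw:sum}, $Z'_{\mathcal J}$ is $p$-essential, and by Lemma~\ref{lem:reset}(b) so is $Z'$. Hence $p\notin\mathcal P(R)$.
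\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:precise}]
In \S\ref{subsec:closed} we constructed the manifolds $Q_k$, in an orientable and a nonorientable version, and showed that they are homeomorphic. By Lemma~\ref{lem:cover}(b), $R_0$ is diffeomorphic to $\R^4$, so they are aspherical. With Lemma~\ref{lem:hyperbolic}, this gives part (a) of Theorem~\ref{thm:precise}. Part (c) follows from Proposition~\ref{prop:primes}.

For $k\geq1$, the set $\mathcal P(R_k)$ is nonempty, whereas $\mathcal P(R_0)$ is empty. So $R_k$ is homeomorphic but not diffeomorphic to $\R^4$. It is small by Lemma~\ref{lem:cover}(a), which proves (b). Theorem~\ref{thm:main} follows by letting $k$ range over $0$ and the primes.
\end{proof}

\begin{remark}
\textbf{(a)} The manifolds $Q_k$, for $k$ zero or squarefree, remain distinct in all covers, finite or infinite. Indeed, a diffeomorphism between connected covers of $Q_j$ and $Q_k$ would lift to the universal covers.

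\textbf{(b)} One would like to know whether \emph{every} closed smooth aspherical 4-manifold has infinitely many smooth structures, even modulo sums with homotopy spheres. We do not prove this. Our argument needs the whole universal cover to be assembled from chains, and so it says nothing about $T^4$ or about manifolds with a hyperbolic metric. For the same reason, it does not decide whether the particular pair constructed in \cite{DHHRS} has diffeomorphic universal covers.
\end{remark}

\end{document}
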